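# A Screened Primal-Dual Method with Optimal Oracle Complexity for Convex Programs with Many Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** In many convex programs the constraints far outnumber the variables, and evaluating them dominates the cost. For $n$ variables and $M$ black-box convex constraints, cutting-plane methods and Clarkson's algorithm reach high accuracy after about $n$ evaluations of every constraint. We show that the optimal number is $\sqrt n$, up to logarithmic factors. Our method follows the central path of the entropic barrier of $\sqrt M$ randomly chosen constraints and screens all constraints at a few random points per iteration. It makes $\tilde O(M\sqrt n+\sqrt M\,\mathrm{poly}(n))$ queries, depends only logarithmically on the accuracy, and needs neither smoothness nor a constraint qualification. We prove a matching lower bound for all randomized algorithms. Together with a known low-accuracy method, these results show that minimizing the maximum of $M\ge\mathrm{poly}(n)$ convex $L$-Lipschitz functions over a ball of radius $R$ has complexity $\tilde\Theta(M\min\{(LR/\varepsilon)^{2/3},\sqrt n\})$. The method also extends to expectation constraints.

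## 1 Introduction

Methods for function-constrained optimization are often designed to avoid looking at all the constraints. The adaptive primal-dual method of Yan and Xu [24], for instance, is tested on programs with $10^4$ quadratic constraints, of which it samples ten per step. This raises a basic question: how often must each constraint be looked at?

We study this question for

$$
f^*=\min_{x\in X} f_0(x)\quad\text{s.t.}\quad f_j(x)\le 0,\ j\in[M], \tag{1.1}
$$

where $X\subset\mathbb R^n$ is a known convex body and each $f_j$ is convex and Lipschitz, possibly of the form $f_j(x)=\mathbb E[F_j(x;\xi)]$. A point $x\in X$ is an *$\varepsilon$-solution* if $f_0(x)\le f^*+\varepsilon$ and $f_j(x)\le\varepsilon$ for all $j\in[M]$. Bisection on the objective value reduces (1.1) to

$$
h^*=\min_{x\in X}\Big\{h(x)\equiv\max_{j\in[M]}h_j(x)\Big\}. \tag{1.2}
$$

One query returns the value and a subgradient of one function at one point. We count queries and do not charge for other computation.

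### 1.1 Motivating applications

**Scenario approximation.** A chance constraint is commonly replaced by $M$ sampled constraints [7]. For a violation probability $\varrho$, one takes $M$ of order $n/\varrho$, which is very large when high reliability is required.

**Error-rate and fairness constraints.** Bounding the loss of a classifier on each of many subpopulations gives one expectation constraint per subpopulation.

**Constraints stored out of memory.** If the constraints can only be read in sequence, the relevant cost is the number of passes over them.

### 1.2 Related work

#### 1.2.1 Existing methods for (1.1) and (1.2)

Let $L$ be the Lipschitz constant and $R$ the radius of $X$. Stochastic gradient methods for (1.1) [4, 14, 23, 24, 25] have cheap iterations, but on nonsmooth problems they need order $\varepsilon^{-2}$ of them.

For (1.2), Carmon, Jambulapati, Jin and Sidford [8] use $\tilde O(M(LR/\varepsilon)^{2/3}+(LR/\varepsilon)^2)$ queries; see also [2]. They prove that this is optimal when the dimension is sufficiently large.

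At high accuracy, cutting-plane methods [22] use $\tilde O(Mn)$ queries. Clarkson's sampling algorithm [9, 11] also has leading term $Mn$. Cutting-plane methods with noisy gradients are studied in [19].

For *linear* constraints, Lee and Sidford [15] give an interior-point method with $\tilde O(\sqrt n)$ iterations, and [16] gives a streaming version. These methods compute weights from the explicit constraint matrix. For general convex constraints, we know of no high-accuracy bound with a leading term smaller than $Mn$.

#### 1.2.2 Ideas that we build on

Sampling about $\sqrt M$ constraints so that few others are violated is Clarkson's idea [9]. The entropic barrier is due to Bubeck and Eldan [5]. Its central path is the annealing path of Kalai and Vempala [12], as shown in [1]. Following a barrier path while keeping other constraints explicit appears in [21].

Applied to all of (1.2), annealing checks every constraint at every step of a long random walk. Our new step is to take the barrier from the *sample only* and to impose the full constraint list on the *mean* of the annealing distribution. A few draws from that distribution then identify every constraint that matters for the next step.

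Our lower bound hides the links of a chain among the $M$ functions, as in [8]. It shields the links with a variant of the wall function of Bubeck, Jiang, Lee, Li and Sidford [6].

### 1.3 Contributions

- We solve (1.2) with $\tilde O(M\sqrt n+\sqrt M\,\mathrm{poly}(n))$ queries and $O(\sqrt n\log(2nLR/\varepsilon))$ passes over the functions (Theorem 3.7). The same query bound holds for (1.1), without a constraint qualification (Corollary 3.8).
- We extend the method to expectation constraints (Theorem 4.1). The noise level of the constraint values enters through a term $M\sigma^2/\varepsilon^2$ with no polynomial factor of the dimension.
- We prove that every randomized algorithm needs $\Omega(M\min\{(LR/\varepsilon)^{2/3},\sqrt{n/\log M},M\})$ queries (Theorem 5.2). For $M\ge\mathrm{poly}(n)$, this determines the complexity of (1.2) at every accuracy, up to logarithmic factors (Corollary 5.3).

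### 1.4 Notation

We write $[M]=\{1,\dots,M\}$, $\|\cdot\|$ for the Euclidean norm, and $B(x,r)$ for a closed ball. For a positive definite matrix $H$, $\|v\|_H=\sqrt{v^\top Hv}$. The symbol $\mathrm{poly}$ denotes a polynomial of absolute degree. The symbols $\tilde O$ and $\tilde\Theta$ hide powers of the logarithms of the problem parameters.

## 2 Screened primal-dual method

We describe the method for (1.2). After rescaling, each $h_j$ is $1$-Lipschitz, $B(x_0,r)\subset X\subset B(x_0,1)$, and $\varepsilon\in(0,1]$. Set $d=n+1$ and $\delta=\varepsilon/8$.

We distinguish two kinds of queries:

- A *first-order query* returns $h_j(x)$ and a subgradient exactly.
- A *value query* returns any $\hat h_j(x)$ with $|\hat h_j(x)-h_j(x)|\le\delta$.

An exact oracle serves both purposes. The distinction is used in Section 4.

We first compute $\hat h_j(x_0)$ for all $j$ and subtract a common constant from the functions so that $\max_j\hat h_j(x_0)=0$. Then $|h|\le 1+\delta$ on $X$. Write $y=(x,\tau)\in\mathbb R^d$ and $c=(0,1)$, so that $\langle c,y\rangle=\tau$, and define

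$$
Y=X\times[-2,6],\qquad g_j(y)=h_j(x)-\tau,\qquad \Omega_j=\{y\in Y:g_j(y)\le0\},\qquad \Omega=\bigcap_{j\in[M]}\Omega_j .
$$

Problem (1.2) is to minimize $\langle c,y\rangle$ over $\Omega$.

**The sampled body.** Let $S$ consist of $m=\lceil\sqrt M\rceil$ independent uniform indices from $[M]$, and let

$$
P=\{y\in Y: g_j(y)\le-4\delta\ \text{ for all } j\in S\}. \tag{2.1}
$$

Both $P$ and $\Omega$ contain $X\times[2,6]$, and hence the ball $B_0=B((x_0,4),r)$. For $\theta\in\mathbb R^d$, let $\pi_\theta$ be the probability measure on $P$ with density $e^{-\langle\theta,y\rangle-A(\theta)}$, where

$$
A(\theta)=\log\int_P e^{-\langle\theta,y\rangle}\,dy .
$$

Its mean is $\mu(\theta)=-\nabla A(\theta)$ and its covariance is $\Sigma(\theta)=\nabla^2A(\theta)$. We use the local norms and the ellipsoid

$$
\|v\|_\theta=\|v\|_{\Sigma(\theta)},\qquad \|y\|_\theta^*=\|y\|_{\Sigma(\theta)^{-1}},\qquad E(\theta)=\{y:\|y-\mu(\theta)\|_\theta^*\le\tfrac1{10}\}.
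$$

A membership test for $P$ costs only $m$ first-order queries.

**The dual variable.** Instead of $M$ multipliers, we keep one aggregated inequality. A pair $(\nu,b)$ is *valid* if $\langle\nu,y\rangle\le b$ for all $y\in\Omega$. The state of the method is a valid pair and a path parameter $t>0$. The associated tilt is $\theta=tc+\nu$.

For a failure probability $\alpha\in(0,\frac12]$, the parameters are

$$
\gamma=\frac1{2\sqrt d},\quad \kappa=2^{-10},\quad K=3073\left(\left\lceil\frac{\log(32d/\varepsilon)}{\log(1+\gamma)}\right\rceil+1\right),\quad p=\left\lceil4\log\frac{4MK}{\alpha}\right\rceil . \tag{2.2}
$$

---

**Algorithm 1.** Screened primal-dual method for (1.2)

**Initialization:** draw $S$, and set $t=1/8$, $\nu=0$, $b=0$.

**For** $k=1,\dots,K$:

1. Set $\theta=tc+\nu$. From samples of $\pi_\theta$, compute an empirical mean $\hat\mu$ and covariance $H$ such that, with high probability,
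$$
\|\hat\mu-\mu(\theta)\|_\theta^*\le\tfrac1{128},\qquad \tfrac12\Sigma(\theta)\preceq H\preceq2\Sigma(\theta). \tag{2.3}
$$
2. *Screening.* Draw $p$ new independent points from $\pi_\theta$ and make value queries to all $M$ functions at them. Let $J$ be the set of $j$ such that $\hat h_j(x)>\tau-\delta$ at one or more of these points $(x,\tau)$.
3. *Local problem.* Define
$$
C=\{y\in Y:\langle\nu,y\rangle\le b,\ g_j(y)\le0\ \ \forall j\in J\},\qquad q(y)=\tfrac12\|y-\hat\mu\|_{H^{-1}}^2+b-\langle\nu,y\rangle .
$$
Using only the functions in $J$, find one of the following:
   - (I) a point $\hat y\in C$ with $q(\hat y)\le2\kappa$;
   - (II) an explicit compact convex set $C'$ with $C\subset C'\subset\{y\in Y:\langle\nu,y\rangle\le b\}$ and $\min_{C'}q\ge\kappa$.
4. *Predictor.* In case (I), return $\hat y=(\hat x,\hat\tau)$ if $t\ge4d/\varepsilon$. Otherwise multiply $(t,\nu,b)$ by $1+\gamma$.
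5. *Corrector.* In case (II), let $y'=\arg\min_{C'}q$, $\Delta=H^{-1}(\hat\mu-y')$ and $\eta=1/(4+4\|\Delta\|_H)$. Update
$$
(\nu,b)\leftarrow(1-\eta)\,(\nu,b)+\eta\,\big(\nu+\Delta,\ \langle\nu+\Delta,y'\rangle\big). \tag{2.4}
$$

---

Within an iteration, only Step 2 touches all $M$ functions, and it does so in a single pass.

## 3 Convergence analysis

### 3.1 Technical assumptions

**Assumption 1.** $X$ is a known compact convex set with $B(x_0,r)\subset X\subset B(x_0,R)$, where $x_0$, $r>0$ and $R$ are known.

**Assumption 2.** All functions are convex and $L$-Lipschitz on $X$, and $0<\varepsilon\le LR$. First-order queries are available, and so are value queries with error at most $\varepsilon/8$.

In the proofs we use the normalization $L=R=1$ of Section 2.

### 3.2 Preparatory lemmas

The first lemma collects published facts about exponential measures on a convex body.

**Lemma 3.1.** *Let $\Psi(y)=\inf_{\vartheta}\{A(\vartheta)+\langle\vartheta,y\rangle\}$. For every $\theta\in\mathbb R^d$ the following hold.*

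*(a) If $\|v\|_\theta\le\frac12$, then $\Sigma(\theta+v)\succeq\frac14\Sigma(\theta)$ and*
$$A(\theta+v)\le A(\theta)-\langle v,\mu(\theta)\rangle+\|v\|_\theta^2 .$$
*If $\lambda=\|y-\mu(\theta)\|_\theta^*\le\frac12$, then $A(\theta)+\langle\theta,y\rangle-\Psi(y)\le\lambda^2$.*

*(b) $\|\theta\|_\theta\le\sqrt d$, and $\langle\theta,\mu(\theta)-y\rangle\le d$ for all $y\in P$.*

*(c) Every closed halfspace that meets $E(\theta)$ has $\pi_\theta$-measure at least $\frac14$.*

*(d) $\Sigma(0)\succeq r^2(d+1)^{-2}I$.*

*(e) A point whose law is within total variation distance $\zeta$ of $\pi_\theta$ can be generated with $\mathrm{poly}(d,\log\frac2r,\log(2+\|\theta\|),\log\frac1\zeta)$ membership tests for $P$.*

Part (a) holds because $A$ is standard self-concordant [5]; see [20, Section 5.1] for these consequences. The first claim of (b) is the bound $\mathrm{Var}(\log\text{density})\le d$ for log-concave densities [10]. The second claim is from [12].

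Part (c) follows from two properties of a real log-concave variable with mean zero and variance one [18, Lemmas 5.4 and 5.5]. It is nonnegative with probability at least $1/e$, and its density is at most one. We then use $1/e-1/10>1/4$.

Part (d) follows from $P\subset\mu(0)+(d+1)\Sigma(0)^{1/2}B(0,1)$ [13, Theorem 4.1]. Part (e) is polynomial-time log-concave sampling [12, 17].

The remaining lemmas are proved in Appendices A–E. They treat samples from $\pi_\theta$ as exact. The first two say that screening keeps few constraints and misses none that matter.

**Lemma 3.2.** *Let $\Lambda=d\log(21/\delta)+\log(4/\alpha)$. With probability at least $1-\alpha/4$ over $S$, every $y\in P$ satisfies*
$$|\{j\in[M]: g_j(y)>-2\delta\}|\le\Lambda\sqrt M .$$
*On this event, $|J|\le p\Lambda\sqrt M$ in every iteration.*

**Lemma 3.3.** *In each iteration, conditionally on the past, the following holds with probability at least $1-\alpha/(4K)$:*
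$$E(\theta)\subset\Omega_j\quad\text{for all } j\notin J. \tag{3.1}$$

The next lemma bounds the cost of Step 3.

**Lemma 3.4.** *Suppose that (2.3) has held in all iterations so far and that $(\nu,b)$ is valid. Then $\log(2+\|\theta\|)=O(K+\log\frac1r)$, and Step 3 can be completed with $O(|J|\,d^2(K+\log\frac1r))$ first-order queries.*

We measure progress by the primal-dual gap

$$
G(t,\nu,b;y)=A(tc+\nu)+b+t\langle c,y\rangle-\Psi(y).
$$

With $\theta=tc+\nu$, it splits as

$$
G(t,\nu,b;y)=\big[A(\theta)+\langle\theta,y\rangle-\Psi(y)\big]+\big[b-\langle\nu,y\rangle\big]. \tag{3.2}
$$

Hence $G\ge0$ whenever $(\nu,b)$ is valid and $y\in\Omega$.

**Lemma 3.5 (Corrector).** *Suppose that $(\nu,b)$ is valid, (2.3) holds, and case (II) occurs. Then (2.4) produces a valid pair and decreases $A(tc+\nu)+b$ by at least $\kappa/9$.*

**Lemma 3.6 (Predictor).** *Suppose that $(\nu,b)$ is valid, (2.3) and (3.1) hold, and case (I) occurs. Then $\hat y\in\Omega$, and*

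$$
G\big((1+\gamma)t,(1+\gamma)\nu,(1+\gamma)b;\hat y\big)\le\tfrac13,\qquad \hat\tau\le h^*+4\delta+\frac{2d}{t}.
$$

### 3.3 Main convergence results

**Theorem 3.7.** *Let Assumptions 1 and 2 hold, and let $\lambda_\varepsilon=\log(2nLR/\varepsilon)$. With probability at least $1-\alpha$, Algorithm 1 returns $(\hat x,\hat\tau)$ with $\hat x\in X$ and*

$$h(\hat x)\le\hat\tau\le h^*+\varepsilon .$$

*It makes*

$$
O\Big(M\sqrt n\;\lambda_\varepsilon\log\frac{Mn(1+\lambda_\varepsilon)}{\alpha}\Big)\ \text{ value queries},
$$

*arranged in $O(\sqrt n\,\lambda_\varepsilon)$ passes, and*

$$
\sqrt M\cdot\mathrm{poly}\Big(n,\log 2M,\lambda_\varepsilon,\log\frac{2R}r,\frac1\alpha\Big)\ \text{ first-order queries}.
$$

*Proof.* Assume first that the samples are exact. An isotropic log-concave vector in $\mathbb R^d$ has fourth moment $O(d^2)$. By Markov's inequality, $O(d^2K/\alpha)$ samples therefore give (2.3) with probability at least $1-\alpha/(4K)$.

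Combining this with Lemmas 3.2 and 3.3, we obtain an event of probability at least $1-3\alpha/4$ on which the conclusion of Lemma 3.2 holds and both (2.3) and (3.1) hold in every iteration. We work on this event. The pair $(0,0)$ is valid, and both updates preserve validity.

We claim that whenever $t$ takes a new value, some $y\in\Omega$ satisfies $G(t,\nu,b;y)\le\frac13$. After a predictor step, this is Lemma 3.6.

For the initial state, take $y=\mu(0)$. The sections of $P$ grow with $\tau\in[-2,6]$, so the last coordinate of $\mu(0)$ is at least $2$. Thus $\mu(0)\in X\times[2,6]\subset\Omega$. Since $\tau$ ranges over an interval of length $8$, its variance is at most $16$, and so $\|c/8\|_0\le\frac12$. Also $\Psi(\mu(0))=A(0)$. Lemma 3.1(a) now gives

$$
G(\tfrac18,0,0;\mu(0))=A(c/8)-A(0)+\langle c/8,\mu(0)\rangle\le\tfrac14 ,
$$

which proves the claim.

While $t$ is fixed, Lemma 3.5 shows that each corrector step decreases $G(t,\nu,b;y)$ by at least $\kappa/9$ for this same $y$. The gap is nonnegative by (3.2). Hence at most $3/\kappa=3072$ corrector steps occur before case (I).

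After $\lceil\log(32d/\varepsilon)/\log(1+\gamma)\rceil$ predictor steps we have $t\ge4d/\varepsilon$. The algorithm therefore returns within $K$ iterations. By Lemma 3.6, its output lies in $\Omega$ and satisfies $\hat\tau\le h^*+\varepsilon/2+\varepsilon/2$.

There are at most $M(1+pK)$ value queries, and $K=O(\sqrt n\,\lambda_\varepsilon)$. First-order queries are used only for sampling and in Step 3. Each membership test for $P$ costs $m$ queries, so Lemmas 3.1(e), 3.2 and 3.4 give the stated bound on their number.

Finally, choose $\zeta$ in Lemma 3.1(e) to be $\alpha/4$ divided by the total number of samples. The actual run can then be coupled with the exact one so that they differ with probability at most $\alpha/4$. Stopping any run that exceeds the query budgets makes the cost bounds unconditional. ∎

**Corollary 3.8.** *Let Assumptions 1 and 2 hold, and let (1.1) be feasible. With probability at least $0.9$, a $2\varepsilon$-solution can be found with $\tilde O(M\sqrt n)$ value queries and $\tilde O(\sqrt M\,\mathrm{poly}(n))$ first-order queries.*

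*Proof.* For a level $\varphi$, apply Algorithm 1 to $\max\{f_0-\varphi,f_1,\dots,f_M\}$, and say that $\varphi$ *passes* if $\hat\tau\le\varepsilon$. When the run succeeds, every $\varphi\ge f^*$ passes. A passing level also supplies $\hat x$ with $f_0(\hat x)\le\varphi+\varepsilon$ and $f_j(\hat x)\le\varepsilon$ for all $j\in[M]$.

Bisect the interval $[f_0(x_0)-LR,\,f_0(x_0)+LR]$, keeping a passing level as the upper end. The lower end never exceeds $f^*$. After $O(\log(2LR/\varepsilon))$ runs the interval has length at most $\varepsilon$, and the point supplied by its upper end is a $2\varepsilon$-solution. Take $\alpha$ to be $0.1$ divided by the number of runs. ∎

## 4 Extension to expectation constraints

We now let $f_j(x)=\mathbb E[F_j(x;\xi)]$ for $j=0,\dots,M$. A *sample query* returns the value and a subgradient of one $F_j(\cdot;\xi)$ at one point, for a new or previously drawn $\xi$. Let $D_j(x;\xi)=F_j(x;\xi)-F_j(x_0;\xi)$.

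**Assumption 3.** Each $F_j(\cdot;\xi)$ is convex and $L$-Lipschitz on $X$. After centering, $F_j(x_0;\xi)$ is sub-Gaussian with parameter $\sigma$, and $D_j(x;\xi)$ is sub-Gaussian with parameter $s$ for every $x\in X$.

One can always take $s=LR$. If only the right-hand sides of the constraints are random, then $s=0$.

**Theorem 4.1.** *Let Assumptions 1 and 3 hold, let (1.1) be feasible, and let $0<\varepsilon\le LR$. With probability at least $2/3$, a $3\varepsilon$-solution can be found with*

$$
\tilde O\left(\frac{M\sigma^2}{\varepsilon^2}+\Big(M\sqrt n+\sqrt M\,\mathrm{poly}(n)\Big)\Big(1+\frac{s^2}{\varepsilon^2}\Big)\right)\ \text{ sample queries}.
$$

*Proof.* Let $\delta=\varepsilon/8$. With $\tilde O(M(1+\sigma^2/\varepsilon^2))$ queries, compute numbers $e_j$ such that $|e_j-f_j(x_0)|\le\delta/4$ for all $j$, with probability at least $0.95$.

For each $j$, fix $N=\tilde O(1+ns^2/\varepsilon^2)$ independent samples $\xi_{j1},\dots,\xi_{jN}$, and define

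$$
\tilde f_j(x)=e_j-\frac\delta2+\frac1N\sum_{i=1}^ND_j(x;\xi_{ji}).
$$

These functions are convex and $L$-Lipschitz. Apply the sub-Gaussian tail bound on a $\delta/(16L)$-net of $X$. With probability at least $0.95$, every average above is then within $\delta/4$ of its expectation on all of $X$.

On these two events, $f_j-\delta\le\tilde f_j\le f_j$. The program defined by the $\tilde f_j$ is therefore feasible, and its optimal value is at most $f^*$. We apply Corollary 3.8 to it.

A first-order query to $\tilde f_j$ costs $2N$ sample queries. For a value query, we replace the stored samples by $\tilde O(1+s^2/\varepsilon^2)$ fresh ones. With probability at least $0.95$, all the fresh averages are within $\delta/4$ of their expectations, so all the answers are within $\delta$ of $\tilde f_j$.

The output satisfies $f_0(\hat x)\le f^*+2\varepsilon+\delta$ and $f_j(\hat x)\le2\varepsilon+\delta$ for $j\in[M]$. The total failure probability is at most $1/4$. ∎

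**Remark 4.2.** The term $M\sigma^2/\varepsilon^2$ is necessary, by the standard bandit argument. Let $X=[-R,R]$, $5\varepsilon\le LR$, $f_0(x)=-Lx$, and $F_j(x;\xi)=Lx+b_j+\xi$ with $\xi\sim N(0,\sigma^2)$. Compare the instance $b=0$ with the instance in which a single $b_j$ equals $5\varepsilon$. Their sets of $\varepsilon$-solutions are disjoint.

Under $b=0$, an algorithm with $T$ queries samples some constraint $j$ at most $T/M$ times in expectation. For this $j$, the two transcripts have Kullback–Leibler divergence at most $25\varepsilon^2T/(2M\sigma^2)$. Pinsker's inequality forces $T=\Omega(M\sigma^2/\varepsilon^2)$.

Together with Section 5, this shows that Theorem 4.1 is optimal up to logarithms when $M\ge\mathrm{poly}(n)$, $LR/\varepsilon\ge n^{3/4}$ and $s^2=O(\varepsilon^2+\sigma^2/\sqrt n)$.

## 5 A matching lower bound

In this section the algorithm may query anywhere in $\mathbb R^n$ and receives exact answers.

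Let $a_1,\dots,a_\ell$ be orthonormal vectors and let $\beta>0$. For $0\le k\le\ell$, define

$$
W_k(x)=\max\{\langle w,x\rangle:\ \|w\|\le1,\ |\langle w,a_i\rangle|\le\beta\ \text{ for } i\le k\}.
$$

Let $w_k(x)$ be the maximizer of least norm, which is a subgradient of $W_k$ at $x$. Let $x^{\perp k}$ be the projection of $x$ onto the orthogonal complement of $a_1,\dots,a_k$. We call $x$ *$k$-generic* if $|\langle a_i,x\rangle|\le\beta\|x^{\perp k}\|$ for all $i>k$.

The following lemma is proved in Appendix F.

**Lemma 5.1.** *If $x$ is $k$-generic, then $W_\ell(x)=W_k(x)\ge\|x^{\perp k}\|$ and $w_\ell(x)=w_k(x)$.*

**Theorem 5.2.** *Let $M\ge4$, and suppose that*

$$
\ell=\left\lfloor\min\left\{\Big(\frac{LR}{3\varepsilon}\Big)^{2/3},\ \frac1{12}\sqrt{\frac n{\log M}},\ \frac M2\right\}\right\rfloor\ge1 .
$$

*Consider any randomized algorithm that makes at most $\ell M/40$ queries. There are convex $L$-Lipschitz functions $h_1,\dots,h_M$ on $\mathbb R^n$, with a fixed choice of subgradients, such that $h=\max_jh_j$ has a global minimizer in $B(0,R)$ and the output is $\varepsilon$-optimal with probability at most $0.3$.*

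*Proof.* Rescale so that $L=\sqrt2$ and $R=1$. Then $\varepsilon<\ell^{-3/2}/2$. Put $T=\lfloor\ell M/40\rfloor$ and

$$
\beta=\sqrt{\frac{12\log M}{n}},\qquad \rho=\ell^{-1/2},\qquad \phi=\frac{\rho}{6\ell}.
$$

The choice of $\ell$ gives $\beta^2\ell^2\le\frac1{12}$ and $\ell\le n/2$.

*The instance.* Draw a uniformly random orthonormal frame $a_1,\dots,a_\ell$ and, independently, uniformly random distinct indices $j_1,\dots,j_\ell\in[M]$. Define the links

$$
u_1(x)=\rho-\langle a_1,x\rangle,\qquad u_k(x)=\langle a_{k-1}-a_k,x\rangle\quad(2\le k\le\ell).
$$

Set

$$
h_{j_k}=\max\{\phi,\ 2\beta W_\ell,\ u_k\}\quad(k\le\ell),\qquad h_j=\max\{\phi,\ 2\beta W_\ell\}\quad\text{for all other } j .
$$

These functions are convex and $\sqrt2$-Lipschitz. The oracle returns a subgradient of the first maximal term in the order written, using $w_\ell(x)$ for $W_\ell$.

The point $x^*=\rho\sum_ka_k$ has norm one. All links vanish there, and $2\beta W_\ell(x^*)\le2\beta^2\rho\ell\le\phi$. Hence $x^*$ is a global minimizer and $h(x^*)=\phi$.

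*A simulated run.* We keep a stage counter $k$, initially zero. When the algorithm queries the index $j_{k+1}$, we increase $k$ by one before answering. Every query is answered with $W_k$ in place of $W_\ell$ and with the links $u_{k+1},\dots,u_\ell$ deleted.

Suppose that a query point $x$ is $k$-generic for the value of $k$ used to answer it. By Lemma 5.1, replacing $W_\ell$ by $W_k$ changes nothing. The queried index is not $j_{k+1}$, and for $i\ge k+2$ we have

$$
u_i(x)\le2\beta\|x^{\perp k}\|\le2\beta W_\ell(x).
$$

Deleting the links therefore changes nothing either, and the simulated answer equals the true one.

*All points are generic.* Consider one of the $T$ query points or the output, and fix $k$. The event that the counter equals $k$ when this point is handled depends only on the algorithm's random seed, the indices, and $a_1,\dots,a_k$. On that event, the same is true of the point itself.

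Given these data, each $a_i$ with $i>k$ is uniform on the unit sphere of a subspace of dimension $n-k\ge n/2$. By the spherical cap bound [3, Lemma 2.2], it violates the genericity inequality with probability at most $2e^{-\beta^2n/4}=2M^{-3}$. So all $T+1$ points are generic, except with probability at most

$$
2(T+1)\ell M^{-3}\le\tfrac1{80}+M^{-2}\le0.1 .
$$

*The last stage is not reached.* Condition on the seed, the frame and $j_1,\dots,j_k$. This determines the queries of stage $k$ until $j_{k+1}$ is hit. The index $j_{k+1}$ is uniform on $M-k\ge M/2$ values, so the stage ends within $M/20$ queries with probability at most $0.1$. Call such a stage short.

By Markov's inequality, at least $\ell/2$ stages are short with probability at most $0.2$. Otherwise, completing all $\ell$ stages takes more than $\ell M/40$ queries.

*The output is not optimal.* With probability at least $0.7$, the true and simulated runs agree, and the output $\hat x$ is $k$-generic for some $k<\ell$. In that case

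$$
|\langle a_\ell,\hat x\rangle|\le\beta\|\hat x^{\perp k}\|\le\beta W_\ell(\hat x)\le h(\hat x)/2 .
$$

Summing the links gives

$$
\ell\,h(\hat x)\ge\sum_{i=1}^\ell u_i(\hat x)=\rho-\langle a_\ell,\hat x\rangle\ge\rho-h(\hat x)/2 .
$$

Thus $h(\hat x)\ge2\rho/(3\ell)$, and $h(\hat x)-\phi\ge\rho/(2\ell)>\varepsilon$. Averaging over the instances yields a fixed one with the stated property. ∎

The same order of lower bound holds for (1.1), by minimizing $\tau$ subject to $h_j(x)\le\tau$.

**Corollary 5.3.** *There is an absolute constant $C_0$ with the following property. Let $M\ge(2n)^{C_0}$ and $\varepsilon\le LR/3$. Consider $M$ convex $L$-Lipschitz functions on $\mathbb R^n$ whose maximum has a minimizer in $B(0,R)$. The number of queries needed to minimize the maximum to accuracy $\varepsilon$, with probability $2/3$, is*

$$
\tilde\Theta\Big(M\min\big\{(LR/\varepsilon)^{2/3},\ \sqrt n\big\}\Big).
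$$

*Proof.* If $(LR/\varepsilon)^{2/3}\ge\sqrt n$, use Theorem 3.7 with $X=B(0,R)$. Otherwise use the $\tilde O(M(LR/\varepsilon)^{2/3}+(LR/\varepsilon)^2)$ bound of [8], whose second term is then at most $n^{3/2}\le M$.

The lower bound is Theorem 5.2 when $\ell\ge1$. When $\ell=0$ we have $n=O(\log M)$, and a bound of $\Omega(M)$ suffices. It follows by hiding $\max\{0,L(R\pm x_1)\}$, with a random sign, among $M-1$ zero functions. ∎

## 6 Conclusions

When the constraints of a convex program greatly outnumber its variables, about $\sqrt n$ evaluations per constraint are necessary and sufficient for high accuracy. A barrier built from a small random sample of the constraints is enough to attain this bound.

The result has three limits:

- The polynomial in the lower-order term has high degree because it comes from log-concave sampling. We make no claim of practical efficiency.
- The complexity remains undetermined when $M$ is below this polynomial.
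- For expectation constraints, we do not know whether the term $M\sqrt n\,s^2/\varepsilon^2$ is necessary.

## Appendix A. Proof of Lemma 3.2

The set $Y$ lies in a ball of radius $5$, so it has a $\delta/2$-net $\mathcal N\subset Y$ with $|\mathcal N|\le(21/\delta)^d$. For $y^\circ\in\mathcal N$, let $V(y^\circ)=\{j:g_j(y^\circ)>-3\delta\}$.

If $|V(y^\circ)|>\Lambda M/m$, then $S$ misses $V(y^\circ)$ with probability at most $e^{-\Lambda}$. By a union bound, with probability at least $1-\alpha/4$, every $V(y^\circ)$ that is disjoint from $S$ has at most $\Lambda M/m\le\Lambda\sqrt M$ elements.

Let $y\in P$, and let $y^\circ$ be a net point within $\delta/2$ of it. Each $g_j$ is $\sqrt2$-Lipschitz, so $|g_j(y)-g_j(y^\circ)|<\delta$. By (2.1), $V(y^\circ)$ is disjoint from $S$. It also contains every $j$ with $g_j(y)>-2\delta$. This proves the first claim.

If $\hat h_j(x)>\tau-\delta$, then $g_j(x,\tau)>-2\delta$. The second claim follows because all $p$ screening points lie in $P$. ∎

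## Appendix B. Proof of Lemma 3.3

Suppose that some $y\in E(\theta)$ lies outside the compact convex set $\Omega_j$. Then some closed halfspace contains $y$ and is disjoint from $\Omega_j$. By Lemma 3.1(c), each screening point falls in this halfspace with probability at least $\frac14$.

Such a point $(x,\tau)$ lies in $Y\setminus\Omega_j$. Thus $h_j(x)>\tau$, and $j$ is placed in $J$. Therefore

$$
\mathrm{Prob}(j\notin J)\le(3/4)^p\le\frac{\alpha}{4MK}.
$$

A union bound over $j$ finishes the proof. ∎

## Appendix C. Proof of Lemma 3.4

*Sizes.* Every change of $\theta$ has local norm at most $\frac12$. For the first change, from $0$ to $c/8$, this holds because the variance of $\tau$ is at most $16$. For a predictor step it follows from Lemma 3.1(b). For a corrector step, (2.3) gives $\eta\|\Delta\|_\theta\le\sqrt2\,\eta\|\Delta\|_H\le\frac12$.

Let $U=2^K(d+1)/r$. By Lemma 3.1(a) and (d), $\Sigma(\theta)\succeq U^{-2}I$ in every iteration. Consequently $\|\theta\|\le KU$ and $\|H^{-1}\|\le2U^2$. We also have $t\le6d/\varepsilon$, $\hat\mu\in Y$ and $\operatorname{diam}Y\le9$. Hence $\|\nu\|\le KU+6d/\varepsilon$ and $\|\Delta\|\le18U^2$.

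Consider the affine function $b-\langle\nu,\cdot\rangle$. A predictor step multiplies it by at most $3/2$. A corrector step averages it with $\langle\nu+\Delta,y'-\cdot\rangle$, which is bounded by $9\|\nu+\Delta\|$ on $Y$. It follows that $Q=\max\{1,\max_Yq\}$ satisfies $\log Q=O(K+\log\frac1r)$.

*Solving the local problem.* Run the central-cut ellipsoid method from a ball of radius $5$ that contains $Y$. At a center $z$, apply the first of the following rules that fits.

1. If $z\notin Y$ or $\langle\nu,z\rangle>b$, cut with a separating hyperplane.
2. If $g_j(z)>0$ for some $j\in J$, take a subgradient $v$ of $g_j$ at $z$. Record the halfspace $\{y:g_j(z)+\langle v,y-z\rangle\le0\}$ and cut with $v$.
3. If $q(z)>2\kappa$, cut with $\nabla q(z)$. If this gradient vanishes, then $q>2\kappa$ everywhere, and we stop with case (II).
4. Otherwise return $\hat y=z$, which is case (I).

Each center costs at most $|J|$ queries. Let $C'$ be the intersection of $Y$, the halfspace $\{\langle\nu,y\rangle\le b\}$, and all recorded halfspaces. Then $B_0\subset\Omega\subset C\subset C'$, and no cut removes a point of $C'\cap\{q\le2\kappa\}$.

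After $O(d^2\log(5Q/(\kappa r)))$ cuts, the ellipsoid has smaller volume than a ball of radius $\kappa r/Q$. Suppose that some $y\in C'$ had $q(y)<\kappa$. By convexity, the ball $(1-\kappa/Q)\,y+(\kappa/Q)B_0$ would lie in $C'\cap\{q\le2\kappa\}$. This ball has radius $\kappa r/Q$, a contradiction. Hence case (II) holds. ∎

## Appendix D. Proof of Lemma 3.5

We have $\nabla q(y')=-(\nu+\Delta)$. Optimality of $y'$ therefore gives

$$\langle\nu+\Delta,y\rangle\le\langle\nu+\Delta,y'\rangle\quad\text{for all } y\in C'\supset\Omega .$$

Thus (2.4) is a convex combination of two valid pairs, and it is valid.

Write

$$\mu=\mu(\theta),\qquad u=\|\Delta\|_H=\|y'-\hat\mu\|_{H^{-1}},\qquad \omega=b-\langle\nu,y'\rangle\ge0,\qquad \bar q=q(y')=\tfrac12u^2+\omega\ge\kappa .$$

The update adds $\eta\Delta$ to $\theta$ and $\eta(\langle\Delta,y'\rangle-\omega)$ to $b$. By (2.3), $\|\Delta\|_\theta\le\sqrt2\,u$, so $\|\eta\Delta\|_\theta\le\frac12$. By Lemma 3.1(a), the change in $A(\theta)+b$ is at most

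$$
\begin{aligned}
\eta\big(\langle\Delta,y'-\mu\rangle-\omega\big)+2\eta^2u^2
&=\eta\big(-u^2+\langle\Delta,\hat\mu-\mu\rangle-\omega+2\eta u^2\big)\\
&\le\eta\Big(-\bar q+\frac{\sqrt2\,u}{128}\Big).
\end{aligned}
$$

The last step uses $\eta\le\frac14$ and (2.3).

Since $u\le\sqrt{2\bar q}$ and $\sqrt{\bar q}\ge\frac1{32}$, we have $\sqrt2\,u/128\le\sqrt{\bar q}/64\le\bar q/2$. The decrease is therefore at least

$$
\frac{\eta\bar q}2\ge\frac{\bar q}{8(1+\sqrt{2\bar q})}\ge\frac{\kappa}{8(1+\sqrt{2\kappa})}\ge\frac\kappa9 .\qquad∎
$$

## Appendix E. Proof of Lemma 3.6

Write $\mu=\mu(\theta)$. Both terms of $q$ are nonnegative on $C$. Hence $0\le b-\langle\nu,\hat y\rangle\le2\kappa$ and $\|\hat y-\hat\mu\|_{H^{-1}}^2\le4\kappa$. By (2.3),

$$
\|\hat y-\mu\|_\theta^*\le\sqrt{8\kappa}+\tfrac1{128}\le\tfrac1{10}.
$$

So $\hat y\in E(\theta)$, and (3.1) gives $\hat y\in\Omega_j$ for $j\notin J$. For $j\in J$ the same holds because $\hat y\in C$. Thus $\hat y\in\Omega$.

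By Lemma 3.1(b), $\|\gamma\theta\|_\theta\le\frac12$ and $|\langle\theta,\hat y-\mu\rangle|\le\sqrt d/10$. Using (3.2) and Lemma 3.1(a), the gap after scaling is at most

$$
\big[A(\theta)+\langle\theta,\hat y\rangle-\Psi(\hat y)\big]+\gamma\langle\theta,\hat y-\mu\rangle+\|\gamma\theta\|_\theta^2+(1+\gamma)\big(b-\langle\nu,\hat y\rangle\big)
\le\tfrac1{100}+\tfrac1{20}+\tfrac14+3\kappa<\tfrac13 .
$$

Finally, let $x^*$ solve (1.2) and put $y^*=(x^*,h^*+4\delta)$. This point lies in $P\cap\Omega$. By validity of $(\nu,b)$ and Lemma 3.1(b),

$$
\begin{aligned}
t(\hat\tau-h^*-4\delta)&=\langle\theta,\mu-y^*\rangle+\langle\theta,\hat y-\mu\rangle+\langle\nu,y^*-\hat y\rangle\\
&\le d+\frac{\sqrt d}{10}+2\kappa\le2d .\qquad∎
\end{aligned}
$$

## Appendix F. Proof of Lemma 5.1

The constraints that define $W_k$ involve $w^{\perp k}$ only through its norm. Replacing $w^{\perp k}$ by its projection onto the span of $x^{\perp k}$ preserves feasibility and the objective value, and does not increase $\|w\|$. Hence $w_k(x)^{\perp k}$ is a multiple of $x^{\perp k}$, and its norm is at most one.

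Since $x$ is $k$-generic, $|\langle w_k(x),a_i\rangle|\le\beta$ for all $i>k$. So $w_k(x)$ is feasible for the problem that defines $W_\ell(x)$, whose feasible set is contained in that of $W_k(x)$. The two problems therefore have the same value and the same maximizer of least norm.

The bound $W_k(x)\ge\|x^{\perp k}\|$ follows by taking $w$ to be the unit vector along $x^{\perp k}$, or $w=0$ if $x^{\perp k}=0$. ∎
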